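\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_l}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
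\newcommand{\cP}{\mathcal P}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frm}{\mathfrak m}
\newcommand{\hG}{\widehat G}
\newcommand{\hM}{\widehat M}
\newcommand{\hT}{\widehat T}
\newcommand{\LG}{{}^LG}
\newcommand{\tK}{\widetilde K}

\title{Zariski dense $\LG$-local systems with finite local monodromy are automorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a global field of characteristic $p$, and let $G$ be a quasi-split adjoint group over $K$, possibly non-split and ramified. Suppose that $p$ does not divide the order of the Weyl group.

We prove that an $l$-adic Langlands parameter for $G$ with Zariski dense image and finite local monodromy comes from a cuspidal automorphic representation of $G$ over $K$ itself. Exactly one such representation is generic at every place, and it has multiplicity one. The proof is by descent from the split, everywhere unramified case. It rests on a term-by-term comparison of the twisted and ordinary trace formulae which needs no stabilization.
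\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $K=\bbF_q(X)$ be the function field of a smooth projective curve in characteristic $p$, and let $G$ be a quasi-split adjoint group over $K$, with splitting field $E$ and absolute Weyl group $W$. Fix a prime $l\neq p$, and let $\LG=\hG\rtimes\Gal(E/K)$ be the $L$-group over $\Ql$. The global Langlands conjectures relate two collections of objects:
\begin{itemize}
\item cuspidal automorphic representations $\Pi$ of $G(\bbA_K)$;
\item \emph{parameters}, that is, continuous and almost everywhere unramified homomorphisms $\sigma:\Gamma_K\to\LG(\Ql)$ lifting the projection $\Gamma_K\to\Gal(E/K)$.
\end{itemize}
V.~Lafforgue \cite{Laf18} passes from the first to the second, for every group and with any ramification. Much less is known in the other direction. B\"ockle, Harris, Khare and Thorne \cite{BHKT} showed that if $G$ is split, and $\sigma$ is everywhere unramified with Zariski dense image, then $\sigma$ is automorphic over some finite extension of $K$. Under mild conditions on $p$, the geometric Langlands correspondence \cite{GR,OAI} now shows that no extension is needed. That work also requires $G$ to be split and $\sigma$ to be unramified. Our purpose is to prove the following reciprocity theorem, which requires neither.

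\begin{theorem}\label{thm_intro}
Suppose that $p\nmid\#W$. Let $\sigma:\Gamma_K\to\LG(\Ql)$ be a parameter with Zariski dense image, such that every inertia group has finite image. Then there is a cuspidal automorphic representation $\Pi$ of $G(\bbA_K)$ with the following properties.
\begin{enumerate}
\item At every place $v$ where $\sigma$ is unramified, $\Pi_v$ is unramified and its Satake parameter is the Frobenius class of $\sigma$. At every place, the Genestier--Lafforgue parameter of $\Pi_v$ is the semisimplification of $\sigma|_{W_{K_v}}$.
\item Every $\Pi_v$ is generic.
\item $\Pi$ has multiplicity one in the space of cusp forms. It is the only cuspidal representation which satisfies \textup{(ii)} and matches $\sigma$ at almost all places.
\end{enumerate}
\end{theorem}

The theorem applies to the outer forms ${}^2E_6$, ${}^3D_4$ and ${}^6D_4$ attached to arbitrary covers of $X$, ramified or not, and it allows $\sigma$ to be wildly ramified with arbitrary Swan conductor. As far as we know, no general automorphy theorem was available for these groups, even for unramified $\sigma$. For $\mathrm{PGL}_n$ the theorem is contained in the work of L.~Lafforgue \cite{Laf02}. One consequence is base change along arbitrary finite separable extensions, solvable or not, for the representations in question (Corollary \ref{cor_bc}).

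The theorem is not the whole of the expected reciprocity law, and we say how its hypotheses are used. Zariski density allows us to recognize $\sigma$ from a thin set of Frobenius elements. Finiteness of the local monodromy means that a solvable extension makes $\sigma$ unramified; we do not treat parameters with unipotent monodromy. The condition on $p$ enters through the results we quote and through the structure of local parameters. Finally, adjointness makes certain principal series irreducible.

Our strategy is to choose a solvable extension over which $G$ is split and $\sigma$ is unramified, and then to descend. Cyclic descent for Zariski dense parameters was conjectured in \cite[\S 11.1]{BHKT}. Beuzart-Plessis, Harris and Thorne \cite{BHT} carried out a descent of this kind in order to construct supercuspidal representations of unramified groups. Their argument is conditional on the stabilization of the twisted trace formula over function fields. Unconditional cyclic base change was obtained in \cite{BFHKT} for split groups and large prime degrees. Over number fields, Labesse \cite{Lab99} avoids endoscopy by assuming that there are Steinberg components. Neither device is available here, because the degrees $2$ and $3$ are forced on us, and the representation from which we start is unramified everywhere.

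The proof has four ingredients.
\begin{enumerate}
\item \emph{The split unramified case}, with multiplicity one. We take this from \cite{GR,OAI}.

\item \emph{A simple trace formula with no local hypothesis.} A Hecke operator which kills the Eisenstein spectrum, as in \cite{LV} and \cite[\S 8.3]{BHKT}, makes the spectral side cuspidal. A strongly contracting function at one further place, of the kind used in \cite{FK,Lab90}, then forces every class on the geometric side to be regular elliptic, by the product formula.

\item \emph{A comparison without stabilization.} This is the main new idea. Let $K'/K$ be cyclic of prime degree $r$. The obstruction to matching twisted classes with ordinary classes, compatibly at all places, lies in Galois cohomology groups of maximal tori. These groups are killed by an integer depending only on $W$. We show that the obstruction vanishes if $K'$ lies in a cyclic extension $\tK/K$ of sufficiently divisible degree, and the test functions are supported on local norms from $\tK$. The two geometric sides then agree term by term. The price is that only Hecke operators at places split in $\tK$ may be used. These suffice to isolate a Zariski dense parameter, up to twists which we can count.

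\item \emph{Propagation of multiplicity one.} Descent requires a twisted trace to be non-zero. Here we follow the plan of \cite{BHT}: we use principal series in the steps of degree prime to $\#W$, and Rodier's approximation to the Whittaker functional \cite{Rod} in the others.
\end{enumerate}
The recent preprints \cite{GR,OAI} are used only in Theorem \ref{thm_unramified}, and the preprint \cite{CF} only in Proposition \ref{prop_toral}.

The paper is organized as follows. In \S\ref{sec_notation} we fix notation and record some facts about parameters. In \S\ref{sec_norms} we construct the bijection between ordinary and twisted conjugacy classes. In \S\ref{sec_local} we match test functions and prove the facts we need about local representations. In \S\ref{sec_forms} we compare the trace formulae. In \S\ref{sec_tower} we construct a tower of fields to which the comparison applies, and in \S\ref{sec_automorphy} we deduce Theorem \ref{thm_intro}.

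\section{Notation and preliminaries}\label{sec_notation}

For a field $F$ we write $\Gamma_F=\Gal(F^s/F)$. If $F$ is local, then $W_F$ and $I_F$ are its Weil and inertia groups. For each place $v$ of $K$ we fix an embedding $K^s\to K_v^s$, and we write $q_v$ for the size of the residue field. We fix an isomorphism $\Ql\cong\bbC$.

We assume throughout that $p\nmid\#W$. Until \S\ref{sec_automorphy} we also assume that $G$ is absolutely simple. Then $\hG$ is simply connected, and $\Gal(E/K)$ is a subgroup of $S_3$. We write $Z$ for the centre of $\hG$, and set
\[ d=(\#W)^2. \]
The classification shows that $[E:K]$ and $\#Z$ divide $\#W$, and that $p$ is very good for $G$. It also shows that the primes dividing $\#W$ form an initial segment of the sequence of primes. We fix a pinning of $G$ defined over $K$, with Borel subgroup $B=TN$. This gives a reductive model of $G$ away from the places ramified in $E$.

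Test functions on a locally profinite group are compactly supported, locally constant measures. If $U$ is a compact open subgroup and $\psi$ is a character of $U$, then $e_U$ is the probability Haar measure on $U$ and $e_{U,\psi}=\psi^{-1}e_U$. For a smooth representation $V$ we put $V^{(U,\psi)}=e_{U,\psi}V$. If $\gamma$ has centralizer $C$, equipped with a Haar measure, then its orbital integral against $e_{U,\psi}$ is
\begin{equation}\label{eqn_fixed}
\sum_{gU}\frac{\psi^{-1}(g^{-1}\gamma g)}{\vol(\Stab_C(gU))},
\end{equation}
the sum being over the $C$-orbits of cosets $gU$ fixed by $\gamma$. The analogous formula holds for twisted orbital integrals.

\subsection{Zariski dense parameters}

We call a parameter \emph{dense} if its image is Zariski dense in $\LG$. This property is preserved by finite extension of $K$. By \cite[Th\'eor\`eme VII.6]{Laf02}, a dense parameter is pure of weight $0$. In particular, at a place where inertia has finite image, any Frobenius element has eigenvalues of weight $0$. The \emph{Frobenius class} at an unramified place is the $\hG$-conjugacy class of the semisimple part of the image of Frobenius. The next lemma is a variant of \cite[Proposition 6.4]{BHKT}; see also \cite[\S 2]{BHT}.

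\begin{lemma}\label{lem_dense}
Let $\sigma$ be a dense parameter, and let $\sigma_1$ be a parameter with the same Frobenius classes at a set of places of density one. Then $\sigma$ and $\sigma_1$ are $\hG$-conjugate.
\end{lemma}
\begin{proof}
By the Chebotarev density theorem, $\sigma(w)$ and $\sigma_1(w)$ have $\hG$-conjugate semisimple parts for every $w\in\Gamma_K$. By \cite[Proposition 6.4]{BHKT} we may assume that they agree on $\Gamma_E$. Density then gives $\sigma_1=\eta\sigma$ for a cocycle $\eta:\Gal(E/K)\to Z$.

Let $\tau\in\Gal(E/K)$, and let $\mu$ be a $\tau$-invariant dominant weight of $\hG$. The twisted character of highest weight $\mu$ is a non-zero invariant function on $\hG\tau$. Translation by $\eta(\tau)$ multiplies it by $\mu(\eta(\tau))$, and also fixes it, by density. So $\mu(\eta(\tau))=1$. Every $\tau$-invariant character of $Z$ is the restriction of such a $\mu$, namely its minuscule or zero representative. Hence $\eta(\tau)\in(1-\tau)Z$. Thus $\eta$ is a coboundary on every cyclic subgroup. The Sylow subgroups of $\Gal(E/K)$ are cyclic, so $\eta$ is a coboundary.
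\end{proof}

\subsection{Toral places}

\begin{lemma}\label{lem_levi}
Let $H$ be a connected reductive group over $\Ql$, and let $C\subset H$ be a finite solvable subgroup whose order is prime to that of the Weyl group of $H$. Then $C$ is abelian, and $Z_H(C)$ is a Levi subgroup.
\end{lemma}
\begin{proof}
For abelian $C$ this is standard; a proof is given in \cite[\S 2]{BHT}. If $C$ is not central, then its image in the adjoint group has a non-trivial abelian normal subgroup. So $C$ normalizes a proper Levi subgroup $L$ of $H$. The order of $N_H(L)/L$ divides that of the Weyl group, so $C\subset L$. By induction on $\dim H$, the group $C$ is abelian.
\end{proof}

\begin{definition}\label{def_toral}
Let $\sigma$ be a dense parameter. A place $v$ is \emph{toral} for $\sigma$ if $G$ splits over $K_v$, $q_v>5$, the group $\sigma(I_{K_v})$ is finite of order prime to $\#W$, and the semisimplification of $\sigma|_{W_{K_v}}$ is conjugate into $\hT$. We then write $\chi_v$ for a corresponding character of $T(K_v)$, which is unitary, and $I(\chi_v)$ for its normalized induction to $G(K_v)$.
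\end{definition}

In a finite extension of $K$, every place above a toral place is toral.

\section{Conjugacy classes and their norms}\label{sec_norms}

\begin{definition}
A cyclic extension $K'/K$ of prime degree $r$ is \emph{extendable} if it is contained in a cyclic extension $\tK/K$ of degree $rd^2$.
\end{definition}

Fix such extensions, and an isomorphism $\Gal(\tK/K)\cong\bbZ/rd^2$. Let $\theta\in\Gal(K'/K)$ be the image of $1$. For $w\in\Gamma_K$, let $j(w)\in\{0,\dots,rd^2-1\}$ represent the image of $w$. The formula
\[ j(w)+j(w')-j(ww')=rd^2\,b(w,w') \]
defines a $2$-cocycle $b$ with values in $\bbZ$.

Let $F$ be $K$ or one of its completions, and put $F'=K'\otimes_KF$. The elements $\delta$ and $g^{-1}\delta\theta(g)$ of $G(F')$ are said to be $\theta$-conjugate. We put $\delta_i=\delta\theta(\delta)\cdots\theta^{i-1}(\delta)$ and $\mathrm N\delta=\delta_r$, and we map these elements to $G(F^s)$ by means of $F'\to F^s$. An element of $G(F^s)$ is \emph{strongly regular} if its centralizer is a maximal torus. All Galois cochains are locally constant, and $\partial$ is the coboundary.

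\subsection{Pairs}

The following definition lets us treat the two kinds of conjugacy class together.

\begin{definition}
Let $\epsilon\in\{0,1\}$. A \emph{pair of type $\epsilon$} over $F$ consists of a strongly regular element $\gamma\in G(F^s)$ and a cochain $z:\Gamma_F\to G(F^s)$ such that
\[ z(w)\,w(\gamma)\,z(w)^{-1}=\gamma,\qquad z(w)\,w(z(w'))=\gamma^{\epsilon d^2b(w,w')}z(ww'). \]
For $g\in G(F^s)$, the pair $(g^{-1}\gamma g,\ g^{-1}z(w)w(g))$ is \emph{equivalent} to $(\gamma,z)$.
\end{definition}

The geometric conjugacy class $c$ of $\gamma$ is defined over $F$, and we say that the pair lies over $c$. The maps $\Ad z(w)\circ w$ give the centralizer of $\gamma$ the structure of an $F$-torus $T_c$, and $\gamma$ becomes a point $\gamma_c\in T_c(F)$. Up to canonical isomorphism these depend only on $c$. The Galois group acts on $X^*(T_c)$ through $W\rtimes\Gal(E/K)$, so $T_c$ splits over an extension of degree dividing $d$. By Hilbert's Theorem 90 and corestriction,
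\begin{equation}\label{eqn_killed}
d\cdot H^1(F,T_c)=0.
\end{equation}

A strongly regular $\gamma\in G(F)$ gives the pair $(\gamma,1)$ of type $0$. An element $\delta\in G(F')$ with strongly regular norm gives the pair $(\mathrm N\delta,\ w\mapsto\delta_{j(w)})$ of type $1$. We call a pair \emph{rational} if it is equivalent to one of these.

\begin{lemma}\label{lem_pairs}
\begin{enumerate}
\item These constructions identify the strongly regular conjugacy classes of $G(F)$, and the $\theta$-conjugacy classes of $G(F')$ with strongly regular norm, with the classes of rational pairs of types $0$ and $1$ respectively. In both cases the centralizer, or twisted centralizer, is $T_c(F)$.
\item A pair over $K$ which is rational over every $K_v$ is rational.
\end{enumerate}
\end{lemma}
\begin{proof}
For type $0$, part (i) is clear, and a pair is rational exactly when $z$ is trivial in $H^1(F,G)$. Let $\Omega$ be the group of $(w,i)\in\Gamma_F\times\bbZ$ with $i\equiv j(w)\bmod r$. A pair of type $1$ is a $1$-cocycle of $\Omega$ in $G(F^s)$, with value $\gamma$ at $(1,r)$ and value $z(w)$ at $(w,j(w))$. The subgroup $\Omega_0=(\Gamma_F\cap\Gamma_{K'})\times\{0\}$ is normal, with infinite cyclic quotient. If $F'$ is a field, then the cocycles trivial on $\Omega_0$ correspond to the elements $\delta\in G(F')$, and equivalence corresponds to $\theta$-conjugacy. If $F'=F^r$, then they correspond to the elements of $G(F)$, and the norm identifies $\theta$-conjugacy classes in $G(F)^r$ with conjugacy classes in $G(F)$. This proves (i). It also shows that a pair is rational exactly when its restriction to $\Omega_0$ is a coboundary.

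For a global pair of type $1$, this restriction is a $\theta$-invariant class in $H^1(K',G)$. So (ii) follows from the Hasse principle for $G$ over $K$ and over $K'$, whose proof we recall. By \cite{Har}, the map $H^1(K,G)\to H^2(K,Z_{G^{\rm sc}})$ has trivial kernel. The tori $T$ and $T^{\rm sc}$ are induced, so the target injects into $H^2(K,T^{\rm sc})$, which is a sum of Brauer groups of global fields.
\end{proof}

\subsection{A canonical bijection}

Let $a:\Gamma_F\to T_c(F^s)$ be a cochain with $\partial a=\gamma_c^{d^2b}$. Then $(\gamma,z)\mapsto(\gamma,az)$ is a bijection from the pairs of type $0$ over $c$ to the pairs of type $1$ over $c$. The bijection it induces on equivalence classes is unchanged if $a$ is multiplied by a coboundary.

\begin{definition}
Let $F=K_v$. We say that $c$ is \emph{admissible} if $\gamma_c^b=\partial u$ for some cochain $u:\Gamma_F\to T_c(F^s)$. In this case we write $\xi\mapsto\xi'$ for the bijection on classes of pairs over $c$ defined by $a=u^{d^2}$.
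\end{definition}

Two choices of $u$ differ by a cocycle. So by \eqref{eqn_killed}, the bijection does not depend on $u$.

\begin{proposition}\label{prop_global_bijection}
Let $c$ be a class over $K$ which is admissible at every place. Then there is a bijection $\xi\mapsto\xi'$, from the classes of pairs of type $0$ over $c$ to those of type $1$, such that $(\xi')_v=(\xi_v)'$ for every place $v$.
\end{proposition}
\begin{proof}
The class of $\gamma_c^b$ in $H^2(K,T_c)$ is locally trivial everywhere. By the Hasse principle for the Brauer group, it vanishes over the splitting field of $T_c$. So it is killed by $d$. Choose a global cochain $a_1$ with $\partial a_1=\gamma_c^{db}$, and put $a=a_1^d$. If $\partial u_v=\gamma_c^b$ over $K_v$, then $a_1u_v^{-d}$ is a cocycle of $\Gamma_{K_v}$. By \eqref{eqn_killed}, its $d$-th power $au_v^{-d^2}$ is a coboundary. So $a$ defines the required bijection.
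\end{proof}

\section{Some local calculations}\label{sec_local}

\subsection{Matching functions}

We keep the notation of \S\ref{sec_norms}, with $F=K_v$. Write $\cO$ and $\cO'$ for the rings of integers of $F$ and $F'$, and fix a Haar measure on each $T_c(F)$. If $\xi$ is a rational pair, then $O_\xi$ denotes the corresponding orbital integral on $G(F)$, or twisted orbital integral on $G(F')$. If $\xi$ is not rational, we put $O_\xi=0$.

\begin{definition}
Test functions $f$ on $G(F)$ and $f'$ on $G(F')$ \emph{match} if both have vanishing orbital integrals over every inadmissible class, and $O_\xi(f)=O_{\xi'}(f')$ for every pair $\xi$ of type $0$ over an admissible class.
\end{definition}

\begin{lemma}\label{lem_split}
If $v$ splits completely in $\tK$, then $f_1\otimes\dots\otimes f_r$ matches $f_1*\dots*f_r$, the factors being ordered by $\theta$.
\end{lemma}
\begin{proof}
Here $j$ and $b$ vanish on $\Gamma_F$, so we may take $u=1$. The assertion is then the usual change of variables in $G(F)^r$.
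\end{proof}

The next lemma is Kottwitz's argument for the unit element \cite{Kot}, arranged so as to keep track of individual classes.

\begin{lemma}\label{lem_unit}
If $v$ is unramified in $E\tK$, then $e_{G(\cO)}$ matches $e_{G(\cO')}$.
\end{lemma}
\begin{proof}
We may assume that one of the two functions has a non-zero orbital integral over $c$. Then $\gamma_c$ lies in a compact subgroup of $T_c(F)$. Let $\breve F$ be the completed maximal unramified extension of $F$, with integers $\breve\cO$ and Frobenius $\Fr$. Put $k=j(\Fr)$. The cochain
\[ u_0(\Fr^i)=\gamma_c^{-\lfloor ik/rd^2\rfloor} \]
of the discrete group $\Fr^{\bbZ}$ satisfies $\partial u_0=\gamma_c^b$ and $u_0(\Fr)=1$. Choose a positive multiple $m$ of $rd^2$ such that $u_0(\Fr^m)$ lies in the parahoric subgroup of $T_c(\breve F)$. By Lang's theorem there is $t\in T_c(\breve F)$ such that $u(w)=t^{-1}u_0(w)w(t)$ is trivial at $\Fr^m$. The cocycle $b$ vanishes when either argument is a power of $\Fr^m$. So $u$ factors through $\Fr^\bbZ/\Fr^{m\bbZ}$, and its values are fixed by $\Fr^m$. It is therefore an unramified Galois cochain with $\partial u=\gamma_c^b$, and $c$ is admissible.

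Call a pair $(\gamma,z)$ unramified if $z$ is trivial on $I_F$. Every rational pair is equivalent to an unramified one, and multiplication by $u^{\pm d^2}$ preserves unramified pairs. So we need only consider these. For an unramified pair of either type, let $Y$ be the set of common fixed points of $\gamma$ and $\Phi=z(\Fr)\Fr$ on $G(\breve F)/G(\breve\cO)$. We claim that the orbital integral of the unit is
\[ \sum_{y\in T_c(F)\backslash Y}\vol(\Stab(y))^{-1}. \]
For type $1$, the transformations $\gamma$ and $\Phi$ generate an action of the group of $(\Fr^s,i)\in\Fr^\bbZ\times\bbZ$ with $i\equiv sk\bmod r$. By Lang's theorem, the subgroup with $i=0$ has a fixed point only if the pair is rational. Suppose that the pair comes from $\delta$. If $F'$ is a field, then this subgroup has fixed set $G(F')/G(\cO')$, on which a generator of the quotient group acts as $\delta\theta$. If $F'=F^r$, then the fixed set is $G(F)/G(\cO)$, and the generator acts as $\mathrm N\delta$. In both cases the claim follows from \eqref{eqn_fixed}. The argument for type $0$ is the same.

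Multiplying $z$ by $u^{d^2}$ replaces $\Phi$ by $t^{-d^2}\Phi t^{d^2}$, and hence $Y$ by $t^{-d^2}Y$. This translation commutes with $T_c(F)$, so the two orbital integrals agree.
\end{proof}

\begin{lemma}\label{lem_prop}
Suppose that $r\neq p$. Let $J'\subset G(F')$ be a $\theta$-stable open pro-$p$ subgroup, with a $\theta$-invariant character $\psi'$. Let $J=(J')^\theta$, and let $\psi$ be the character of $J$ with $\psi^r=\psi'|_J$. Then $e_{J,\psi}$ matches $e_{J',\psi'}$.
\end{lemma}
\begin{proof}
We may assume that $\gamma_c$ generates a pro-$p$ group, since otherwise all the orbital integrals vanish. As $p\nmid rd$, we may take $u(w)=\gamma_c^{j(w)/rd^2}$. If $\xi$ comes from $\gamma\in G(F)$, then $\xi'$ comes from $\delta=\gamma^{1/r}\in G(F)$.

The closed subgroup of $G(F')\rtimes\langle\theta\rangle$ generated by $\delta\theta$ contains both $\theta$ and $\delta$. Since $H^1(\langle\theta\rangle,J')$ is trivial, the fixed set of $\theta$ on $G(F')/J'$ is $G(F)/J$. So the fixed points of $\delta\theta$ on $G(F')/J'$ are the fixed points $gJ$ of $\gamma$ on $G(F)/J$. At such a point we have $\psi'(g^{-1}\delta g)=\psi(g^{-1}\gamma g)$. By \eqref{eqn_fixed}, the orbital integrals agree.

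It remains to show that $\xi$ is rational whenever $O_{\xi'}(e_{J',\psi'})\neq0$. In this case $\xi'$ comes from some $\delta\in J'$. Write $\delta\theta$ as a commuting product of a pro-$p$ element and an element of order $r$. The latter is $J'$-conjugate to $\theta$. So after $\theta$-conjugation we have $\delta\in J$, and then $\xi$ comes from $\delta^r$.
\end{proof}

Now suppose that $G$ splits over $F$, and let $\varpi$ be a uniformizer of $F$. For large $m$, the norm maps $1+\varpi^m\cO'$ onto $1+\varpi^{m'}\cO$ for some $m'$. Let $U'\subset G(\cO')$ and $U\subset G(\cO)$ be the principal congruence subgroups of levels $\varpi^m$ and $\varpi^{m'}$. The functions below are the elementary functions of \cite{Lab90}.

\begin{lemma}\label{lem_elementary}
If $m$ is large, then $e_U\,\nu(\varpi)^r\,e_U$ matches $e_{U'}\,\nu(\varpi)\,e_{U'}$ for every strictly dominant $\nu\in d^2X_*(T)$. The elements of the first support, and the norms of the elements of the second, are conjugate to elements of $\nu(\varpi)^r(T(F)\cap U)$. In particular they are strongly regular.
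\end{lemma}
\begin{proof}
Put $T_{U'}=T(F')\cap U'$ and $T_U=T(F)\cap U=\mathrm NT_{U'}$. Put $\Delta=q_v^{r\langle2\rho,\nu\rangle}$, where $2\rho$ is the sum of the positive roots. Each of the two double cosets is a union of $\Delta$ single cosets.

An element of $G(F')$ which $\theta$-conjugates one element of $\nu(\varpi)T_{U'}$ to another also conjugates their norms. It therefore lies in $T(F')$, because $\nu$ is strictly dominant. So the fibres of the map
\[ U'\times\nu(\varpi)T_{U'}\to U'\nu(\varpi)U',\qquad(g,\delta)\mapsto g^{-1}\delta\theta(g), \]
are the orbits of $T_{U'}$. Its Jacobian is $|\det(\Ad(\mathrm N\delta)-1\mid\frg/\mathfrak t)|_F=\Delta$. The image is thus compact and of full measure, so the map is surjective.

It follows that the twisted orbital integrals vanish except on the classes of the elements $\delta\in\nu(\varpi)T_{U'}$. For such $\delta$, the integrand is supported on $RU'$, where $R=\{s\in T(F')\mid s^{-1}\theta(s)\in T_{U'}\}$. By Hilbert's Theorem 90, the index of $T(F)T_{U'}$ in $R$ is $\#H^1(\langle\theta\rangle,T_{U'})$. The Herbrand quotient of $T_{U'}$ is $1$, so the integral equals
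\[ \frac{\#H^1(\langle\theta\rangle,T_{U'})}{\Delta\vol(T_{U'}^\theta)}=\frac1{\Delta\vol(T_U)}. \]
The same calculation without $\theta$ shows that the ordinary orbital integrals take this value on $\nu(\varpi)^rT_U$, and vanish on the other classes.

If $m$ is large, then $\nu(\varpi)^rT_U$ consists of norms from the completion of $\tK$, so these classes $c$ are admissible. Finally, $T_c$ is split, so there is only one class of pairs of each type over $c$.
\end{proof}

\subsection{Whittaker functionals}\label{sec_whittaker}

We need a version of Rodier's construction \cite{Rod} which is compatible with tame extensions. Let $F_0$ be a completion of $K$, with uniformizer $\varpi$. Let $\cO^s\supset\frm^s$ be the valuation ring of $F_0^s$ and its maximal ideal, and normalize the valuation by $\val(\varpi)=1$. The pinning identifies $G$ over $F_0^s$ with a Chevalley group. Let $G(\varpi^n\frm^s)\subset G(\cO^s)$ be the principal congruence subgroup, let $\rho^\vee\in X_*(T)$ be the half-sum of the positive coroots, and put
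\[ J_n=\rho^\vee(\varpi^{-n})\,N(\cO^s)\,G(\varpi^n\frm^s)\,\rho^\vee(\varpi^n). \]
This group is Galois stable. It is the product of its intersections with $N$ and with the opposite Borel subgroup $B^-$. Let $\lambda:N\to\mathbb G_a$ be the sum of the simple root coordinates. It induces a Galois equivariant homomorphism $\lambda:J_n\to F_0^s/\frm^s$ which is trivial on $J_n\cap B^-$.

Fix a character $\psi_0$ of $F_0$ which is trivial on $\varpi\cO_{F_0}$ but not on $\cO_{F_0}$. For a finite tame extension $F/F_0$, put
\[ J_n(F)=J_n\cap G(F),\qquad\psi_F=\psi_0\circ\tr_{F/F_0}\circ\lambda. \]
Then $\psi_F$ is a character of the open pro-$p$ group $J_n(F)$, and the same formula defines a generic character of $N(F)$. We extend these definitions to products of fields. If $F'/F$ is a cyclic \'etale algebra of prime degree $r\neq p$, then $J_n(F')^\theta=J_n(F)$, and $\psi_{F'}$ restricts to $\psi_F^r$. So Lemma \ref{lem_prop} applies to these data.

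\begin{lemma}\label{lem_rodier}
Let $V$ be a smooth representation of $G(F)$, and let $h$ be the Coxeter number. For $n\geq h$, the map $V^{(J_n(F),\psi_F)}\to V_{N(F),\psi_F}$ is injective. The images of these maps increase with $n$, and exhaust the target.
\end{lemma}
\begin{proof}
Write $e_n$ for the idempotent of $(J_n(F),\psi_F)$, and put $N_n=J_n\cap N(F)$. The groups $N_n$ increase to $N(F)$, and the groups $J_n\cap B^-(F)$ decrease to $1$. If $x\in V$ is fixed by $J_n\cap B^-(F)$, then $e_nx=e_{N_n,\psi_F}x$. This proves the assertions about the images. It also shows that if $x\in e_nV$ has zero image, then $e_me_{m-1}\cdots e_{n+1}x=0$ for large $m$. So it is enough to prove that $e_ne_{n+1}e_n$ is a non-zero multiple of $e_n$. This will follow if
\begin{equation}\label{eqn_intertwine}
e_n\,g\,e_n=0\qquad\text{for all }g\in N_{n+1}-N_n.
\end{equation}

Conjugate everything by $\rho^\vee(\varpi^n)$, so that the character is defined by $\varpi^{-n}\lambda$. Let $L/F$ be the splitting field of $G$. Let $s\in(0,1]$ be the least number such that the root coordinates of $g$ satisfy $\val(g_\alpha)\geq-s\hgt(\alpha)$. Let $H\subset G(L)$ be the Moy--Prasad subgroup of depth $n+s$ at the point $s\rho^\vee$. It is defined by the condition that coordinates of height $i$ have valuation at least $n+s-si$, the torus having height $0$. The group $H$ is normalized by $g$ and by $\Gal(L/F)$. It lies in $N(\cO^s)G(\varpi^n\frm^s)$ because $n\geq h$. The character $\psi_L$ factors through the first graded piece of $H$, which we identify with the corresponding graded piece of the Lie algebra.

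Let $i$ be the least height at which some coordinate of $g$ has valuation exactly $-si$. Write the height $i$ part of $g$ as $aX$, where $\val(a)=-si$ and $X\in\frg_i(\cO_L)$ is non-zero modulo the maximal ideal. An invariant form identifies $\lambda$ with a regular nilpotent element of $\frg_{-1}$. In very good characteristic, the centralizer of such an element meets $\frg_i$ trivially \cite{Spr}. So there is $Y\in\frg_{1-i}(\cO_L)$ with $\lambda([X,Y])=1$. For $y\in\cO_L$, the element $Y'=ya^{-1}\varpi^nY$ has depth at least $n+s$, and
\[ \varpi^{-n}\lambda(\Ad(g)Y'-Y')\equiv y\pmod{\frm^s}. \]
Since $L/F_0$ is tame, $\psi_0\circ\tr_{L/F_0}$ is non-trivial on $\cO_L$. Hence $k\mapsto\psi_L(gkg^{-1})\psi_L(k)^{-1}$ is a non-trivial character of $H$. It is invariant under $\Gal(L/F)$, which has order prime to $p$. So it is non-trivial on $H\cap G(F)$, where $\psi_L=\psi_F^{[L:F]}$. This proves \eqref{eqn_intertwine}.
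\end{proof}

\subsection{Representations with toral parameter}

Genestier and Lafforgue \cite{GL} attach a semisimple parameter $\varphi_\pi$ to each irreducible smooth representation $\pi$ of a reductive group over a local function field. Their construction is compatible with parabolic induction and with twisting, and it agrees with that of Fargues and Scholze \cite{LH}. We use two facts about a supercuspidal representation $\tau$ of a split reductive group $M$ over such a field $F$, where $p$ does not divide the order of the Weyl group of $M$.
\begin{itemize}
\item[(a)] There is an elliptic maximal torus $C\subset M$ such that $\varphi_\tau$ agrees on $I_F$ with the composite of a parameter for $C$ and an $L$-embedding ${}^LC\to{}^LM$. This is the comparison with Kaletha's inertial parameter proved by Cotner and Feng \cite[Theorem 1.1.1]{CF}.
\item[(b)] Suppose that $M$ is not a torus, that the residue field has more than $5$ elements, and that Frobenius acts through $\varphi_\tau$ with eigenvalues of weight $0$. Then $\varphi_\tau$ is ramified. This is \cite[Theorem 1.4]{GHS}, which applies because $\tau$ is compactly induced \cite{Fin}.
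\end{itemize}

\begin{proposition}\label{prop_toral}
Let $v$ be a toral place for a dense parameter $\sigma$. Then $I(\chi_v)$ is irreducible. It is the only irreducible representation of $G(K_v)$ whose parameter is the semisimplification of $\sigma|_{W_{K_v}}$.
\end{proposition}
\begin{proof}
Put $F=K_v$. By Lemma \ref{lem_levi}, the centralizer of $\sigma(I_F)$ is a Levi subgroup of $\hG$, so its derived group is simply connected. The centralizer of a semisimple element in such a group is connected. So the parameter has connected centralizer, its $R$-group is trivial, and the unitary principal series $I(\chi_v)$ is irreducible \cite{Key,Sol}.

Let $\pi$ have the given parameter, and let $(M,\tau)$ be its supercuspidal support. We must show that $M$ is a torus. The image of $\varphi_\tau$ is abelian, and $\varphi_\tau(I_F)$ has order prime to $\#W$. Let $L\subset\hM$ be the centralizer of $\varphi_\tau(I_F)$; it is a Levi subgroup. By (a), there is a parameter $\varphi_1:W_F\to\hM$ which agrees with $\varphi_\tau$ on $I_F$, and which normalizes a maximal torus $\widehat C$ and induces its Galois action. The group $\varphi_1(I_F)$ has trivial image in the Weyl group, so $\widehat C\subset L$.

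We have $\varphi_1(wiw^{-1})=\varphi_\tau(wiw^{-1})=\varphi_1(i)$ for $w\in W_F$ and $i\in I_F$. So $\varphi_1(W_F)\subset L$, and the centre of $L$ lies in $\widehat C^{W_F}$. Since $C$ is elliptic, this forces $L=\hM$. Thus $\varphi_\tau(I_F)$ is central in $\hM$. It lies in the connected centre, since the component group of the centre is a quotient of $Z$. After twisting $\tau$ by a character of finite order, we may therefore assume that $\varphi_\tau$ is unramified. Its weights are $0$, so (b) shows that $M$ is a torus.
\end{proof}

\section{Automorphic forms}\label{sec_forms}

Let $\cA_0$ be the space of cusp forms on $G(K)\backslash G(\bbA_K)$. It is a semisimple admissible representation, and it is contained in the space $C_c$ of smooth functions with compact support \cite{MW}. For a dense parameter $\sigma$, let $\cA_\sigma\subset\cA_0$ be the sum of the irreducible subrepresentations whose Satake parameters are the Frobenius classes of $\sigma$ at almost all places. If $S$ is a finite set of places containing those ramified in $E$, we put $U^S=\prod_{v\notin S}G(\cO_{K_v})$.

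\subsection{Summary of known results}

\begin{theorem}[\cite{Laf18}, \cite{GL}]\label{thm_lafforgue}
Let $\Pi$ be a cuspidal automorphic representation of a connected reductive group over $K$, with central character of finite order. There is a parameter $\sigma_\Pi$ such that, for every place $v$, the semisimplification of $\sigma_\Pi|_{W_{K_v}}$ is $\varphi_{\Pi_v}$. Where the group and $\Pi_v$ are unramified, so is $\sigma_\Pi$, and its Frobenius class is the Satake parameter of $\Pi_v$.
\end{theorem}

By Lemma \ref{lem_dense}, if $\Pi\subset\cA_\sigma$ then $\sigma_\Pi$ is conjugate to $\sigma$. Proposition \ref{prop_toral} therefore gives:

\begin{corollary}\label{cor_isotypic}
If $v$ is toral for $\sigma$, then $\cA_\sigma$ is $I(\chi_v)$-isotypic as a representation of $G(K_v)$.
\end{corollary}

\begin{theorem}[\cite{GR}, \cite{OAI}]\label{thm_unramified}
Suppose that $G$ is split, and that $\sigma$ is dense and everywhere unramified. Then the space of everywhere unramified functions in $C_c$ on which the Hecke operators act through $\sigma$ has dimension one.
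\end{theorem}

We explain how to read this from the references, whose assumptions on the characteristic hold when $p\nmid\#W$. Gaitsgory and Raskin \cite[\S 0.2, \S 1.5]{GR} identify the unramified part of $C_c$, compatibly with Hecke operators, with the global sections of the dualizing sheaf on an open and closed substack of the stack of Weil $\hG$-local systems. By the full support theorem of \cite{OAI}, this substack is the whole stack. An irreducible local system forms a connected component, isomorphic to the classifying stack of its finite automorphism group \cite[\S 24.1]{AGKRRV}. So $\sigma$ contributes a line. By Lemma \ref{lem_dense}, no other point of the stack has the same Frobenius classes. Compare \cite[\S 6]{BHT}.

\subsection{Isolating a dense parameter}

A class $\eta\in H^1(K,Z)$ determines an automorphic character $\omega_\eta$ of $G(\bbA_K)$, through Tate duality and the maps $G(K_v)\to H^1(K_v,Z_{G^{\rm sc}})$. Its order divides $\#Z$. It is trivial on $G(K_v)$ if $\eta$ is trivial at $v$, and trivial on $G(\cO_{K_v})$ if $G$ and $\eta$ are unramified at $v$. Multiplication by $\omega_\eta$ carries $\cA_\sigma$ onto $\cA_{\eta\sigma}$.

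\begin{lemma}\label{lem_projector}
Let $\sigma$ be a dense parameter and $\tK/K$ a finite Galois extension, both unramified outside a finite set $S$. Let $U=U_SU^S$ be a compact open subgroup. Let $\cP$ be a set of places outside $S$ which split completely in $\tK$, and suppose that the places above $\cP$ have density one in $\tK$. Let $\bbT$ be the tensor product of the spherical Hecke algebras at the places in $\cP$, and let $\frm\subset\bbT$ be the maximal ideal defined by $\sigma$. Then:
\begin{enumerate}
\item $\cA_0^U[\frm]=\bigoplus_\eta\cA_{\eta\sigma}^U$, where $\eta$ runs over $H^1(\tK/K,Z^{\Gamma_{\tK}})$.
\item There is $t\in1+\frm$ such that $t\,C_c^U\subset\cA_0^U[\frm]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\Pi$ contributes to $\cA_0^U[\frm]$. By Lemma \ref{lem_dense} over $\tK$, we may assume that $\sigma_\Pi$ and $\sigma$ agree on $\Gamma_{\tK}$. Density gives $\sigma_\Pi=\eta\sigma$ for a $Z$-valued cocycle $\eta$ which is trivial on $\Gamma_{\tK}$. Distinct classes $\eta$ give non-conjugate parameters, so the sum in (i) is direct, by Lemma \ref{lem_dense} again. Each summand is killed by $\frm$, by Theorem \ref{thm_lafforgue}.

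For (ii), consider the representations induced from cuspidal representations $\tau$ of proper Levi subgroups $M$. Those with a $U$-fixed vector form finitely many families, each parametrized by a torus $X_M$ of unramified twists. The algebra $\bbT$ acts on each family through a finite homomorphism $\bbT\to\Ql[X_M]$. Suppose that the kernel is contained in $\frm$. Then some member of the family has the eigenvalues of $\sigma$. By Theorem \ref{thm_lafforgue}, these eigenvalues come from an unramified twist of a parameter for $M$. The twist is $l$-adically bounded, because the Frobenius classes of $\sigma$ are. So it is again a parameter with values in ${}^LM$. By Lemma \ref{lem_dense} it is conjugate to $\sigma$ over $\tK$, which contradicts density.

Hence some $t_1\in1+\frm$ kills all of these families. It then kills the pseudo-Eisenstein series of level $U$ attached to proper parabolic subgroups. These are dense in the orthogonal complement of the cusp forms \cite[II.1]{MW}, so $t_1C_c^U\subset\cA_0^U$; compare \cite[Lemma 8.15]{BHKT}. Finally, $\bbT$ acts semisimply on the finite-dimensional space $\cA_0^U$, so some $t_2\in1+\frm$ projects this space onto $\cA_0^U[\frm]$. We take $t=t_2t_1$.
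\end{proof}

\subsection{Comparison of trace formulae}

Suppose given the following data.
\begin{itemize}
\item A dense parameter $\sigma$, with no condition on its ramification.
\item An extendable extension $K'/K$ of degree $r$, with $\tK$ and $\theta$ as in \S\ref{sec_norms}. We put $\sigma'=\sigma|_{\Gamma_{K'}}$ and $K'_v=K'\otimes_KK_v$.
\item A finite set of places $S=S_1\sqcup S_2$, outside which $\sigma$ and $\tK$ are unramified. We require $S_1$ to be a non-empty set of toral places, and $S_2$ to be empty if $r=p$.
\item For each $v\in S_2$, data $(J'_v,\psi'_v)$ and $(J_v,\psi_v)$ as in Lemma \ref{lem_prop}.
\end{itemize}
Let $D(\sigma)$ be the space obtained from $\cA_\sigma$ by taking $U^S$-invariants, the $(J_v,\psi_v)$-isotypic part for $v\in S_2$, and $N(K_v)$-coinvariants for $v\in S_1$. Define $D(\sigma')$ from $\cA_{\sigma'}$ in the same way, using $(J'_v,\psi'_v)$ and $N(K'_v)$. By Corollary \ref{cor_isotypic}, these spaces have finite dimension. The automorphism $\theta$ acts on functions by $(\theta\phi)(g)=\phi(\theta^{-1}g)$. It preserves $\cA_{\sigma'}$, and so acts on $D(\sigma')$.

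\begin{theorem}\label{thm_comparison}
We have $\dim D(\sigma)=\tr(\theta\mid D(\sigma'))$.
\end{theorem}
\begin{proof}
\emph{The test functions.} For $v\in S_1$, fix $U_v$ and $U'_v$ as in Lemma \ref{lem_elementary}. Choose them so small that their intersections with $T$ act trivially on $D(\sigma)$ and $D(\sigma')$. Together with the kernels of the characters at $S_2$ and the hyperspecial subgroups outside $S$, they define a level $U$ over $K$ and a $\theta$-stable level $U'$ over $K'$.

Let $\cP$ be the set of places outside $S$ which split completely in $\tK$, and let $\cP'$ be the set of places of $K'$ above them. Let $\frm\subset\bbT$ and $\frm'\subset\bbT'$ be as in Lemma \ref{lem_projector}. Convolution, as in Lemma \ref{lem_split}, defines a surjective homomorphism $\beta:\bbT'\to\bbT$ with $\beta^{-1}(\frm)=\frm'$. Apply Lemma \ref{lem_projector}(ii) over $K'$ and over $K$, and multiply the first operator by a preimage of the second. We obtain $t'\in1+\frm'$ such that both $t'$ and $t=\beta(t')$ satisfy the conclusion of that lemma.

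Let $\nu=(\nu_v)_{v\in S_1}$ be a tuple of strictly dominant elements of $d^2X_*(T)$. Define $f$ on $G(\bbA_K)$ and $f'$ on $G(\bbA_{K'})$ by taking $t$ and $t'$ at $\cP$, the functions of Lemma \ref{lem_elementary} at $S_1$, those of Lemma \ref{lem_prop} at $S_2$, and those of Lemma \ref{lem_unit} elsewhere. Then $(f,f')$ is a finite sum of pairs of pure tensors which match at every place.

Write $R$ for right translation. The operator $R(f)$ maps $C_c^U$ into the finite-dimensional subspace $\cA_0^U[\frm]$. So its matrix in the basis of characteristic functions of points has finitely many non-zero rows, and its trace on this subspace is the sum of the diagonal entries. The same applies to $R(f')\theta$. Thus
\begin{align}
\tr(R(f)\mid\cA_0^U[\frm])&=\int_{G(K)\backslash G(\bbA_K)}\sum_{\gamma\in G(K)}f(g^{-1}\gamma g)\,dg,\label{eqn_tf}\\
\tr(R(f')\theta\mid\cA_0^{U'}[\frm'])&=\int_{G(K')\backslash G(\bbA_{K'})}\sum_{\delta\in G(K')}f'(g^{-1}\delta\theta(g))\,dg,\label{eqn_ttf}
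\end{align}
where the Haar measures $dg$ are used to identify measures with functions.

\emph{The geometric sides.} Since $S_1$ is non-empty, Lemma \ref{lem_elementary} shows that every $\gamma$ and every $\mathrm N\delta$ which contributes is strongly regular. Let $c$ be its class, and suppose that $T_c$ has a non-zero $K$-rational cocharacter. The sum $\mu$ of the roots which are positive on this cocharacter is a non-zero $K$-rational character of $T_c$. The product formula gives
\[ \sum_v\log|\mu(\gamma_c)|_v=0. \]
The sum of the terms with $v\notin S_1$ is bounded independently of $\nu$ and $c$. The term at $v\in S_1$ is $-r\langle\mu_v,\nu_v\rangle\log q_v$, where $\mu_v$ belongs to the finite set $\Sigma$ of non-zero sums of distinct roots of $T$. Fix $x\in S_1$. There is a constant $A$ such that we reach a contradiction whenever
\begin{equation}\label{eqn_cone}
|\langle\mu,\nu_x\rangle|>A\Bigl(1+\sum_{v\in S_1-\{x\}}\|\nu_v\|\Bigr)\qquad\text{for all }\mu\in\Sigma.
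\end{equation}
We assume \eqref{eqn_cone} from now on. Then every $T_c$ which occurs is anisotropic, so $T_c(K)\backslash T_c(\bbA_K)$ is compact.

By Lemma \ref{lem_pairs}, for pure tensors the right-hand sides of \eqref{eqn_tf} and \eqref{eqn_ttf} unfold to
\[ \sum_c\vol(T_c(K)\backslash T_c(\bbA_K))\sum_\xi\prod_vO_{\xi_v}(f_v),\qquad
\sum_c\vol(T_c(K)\backslash T_c(\bbA_K))\sum_\zeta\prod_vO_{\zeta_v}(f'_v). \]
Here $\xi$ and $\zeta$ run over all classes of pairs over $c$, of types $0$ and $1$ respectively; by Lemma \ref{lem_pairs}(ii), the non-rational pairs contribute zero. A class $c$ contributes to either sum only if it is admissible at every place. In that case Proposition \ref{prop_global_bijection} gives a bijection $\xi\mapsto\zeta$, and corresponding terms are equal because the functions match.

The first sum has finitely many non-zero terms, since only finitely many strongly regular classes of $G(K)$ have a $G(\bbA_K)$-conjugate in a given compact set. Hence so does the second. The same holds for the non-negative majorants obtained by replacing the characters at $S_2$ by $1$, and $t'$ by its absolute value. This justifies the unfolding. So \eqref{eqn_tf} and \eqref{eqn_ttf} are equal.

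\emph{The spectral sides.} Put $Z_1=Z^{\Gamma_{\tK}}$, and let $\eta\in H^1(\tK/K,Z_1)$. The character $\omega_\eta$ is trivial on the support of $f$. Indeed, it is trivial at $\cP$ and unramified outside $S$, and its order is prime to $p$ and divides $d$. By Lemma \ref{lem_projector}(i), the left-hand side of \eqref{eqn_tf} is therefore
\[ \#H^1(\tK/K,Z_1)\cdot\tr(R(f)\mid\cA_\sigma). \]
Over $K'$, the automorphism $\theta$ permutes the spaces $\cA_{\eta\sigma'}$. Only the $\theta$-invariant classes $\eta$ contribute to the trace, and for these, multiplication by $\omega_\eta$ commutes with $R(f')\theta$. So the left-hand side of \eqref{eqn_ttf} is
\[ \#H^1(\tK/K',Z_1)^\theta\cdot\tr(R(f')\theta\mid\cA_{\sigma'}). \]
The two numerical factors are equal. To see this, let $\tau$ generate $\Gal(\tK/K)$. The group $\langle\tau^r\rangle$ has order $d^2$, and acts on $Z_1$ through a quotient of order dividing $[E:K]$. So its norm element kills $Z_1$. It follows that
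\[ H^1(\tK/K,Z_1)=Z_1/(\tau-1),\qquad H^1(\tK/K',Z_1)=Z_1/(\tau^r-1). \]
The invariants and coinvariants of $\tau$ on the latter finite group have the same order, as required.

We conclude that $\tr(R(f)\mid\cA_\sigma)=\tr(R(f')\theta\mid\cA_{\sigma'})$. The operators $t$ and $t'$ act as the identity on the vectors of level $U$ and $U'$ in these spaces. For $v\in S_1$ and an admissible representation $V$ of $G(K_v)$, the map $V^{U_v}\to(V_{N(K_v)})^{T\cap U_v}$ is surjective. It intertwines $e_{U_v}\nu_v(\varpi_v)^re_{U_v}$ with $\nu_v(\varpi_v)^r$, and the former operator is nilpotent on its kernel \cite[\S 4.1]{Cas}. The same holds $\theta$-equivariantly over $K'_v$. Writing $\nu(\varpi)=(\nu_v(\varpi_v))_{v\in S_1}$, we obtain
\[ \tr(\nu(\varpi)^r\mid D(\sigma))=\tr(\nu(\varpi)\theta\mid D(\sigma')). \]
Both sides are finite linear combinations of characters of the lattice $(d^2X_*(T))^{S_1}$. They agree at the strictly dominant $\nu$ satisfying \eqref{eqn_cone}, and these include all lattice points in a translate of a non-empty open cone. So they agree for all $\nu$, and the theorem is the case $\nu=0$.
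\end{proof}

\section{A tower of cyclic extensions}\label{sec_tower}

A ramified cyclic extension need not be extendable, for lack of roots of unity. We therefore begin our tower by extending the field of constants.

\begin{proposition}\label{prop_tower}
Let $\sigma$ be a dense parameter with finite image on every inertia group, and let $v_0$ be a place where $\sigma$ is unramified. There is a tower
\[ K=K_0\subset K_1\subset\dots\subset K_a\subset\dots\subset K_b \]
of extendable extensions with the following properties.
\begin{enumerate}
\item For $i<a$, the degree $[K_{i+1}:K_i]$ divides $\#W$, and the cyclic extension $\tK_i/K_i$ containing $K_{i+1}$ can be chosen unramified above $v_0$.
\item $G$ splits over $K_a$, and every place of $K_a$ is toral.
\item For $i\geq a$, the degree $[K_{i+1}:K_i]$ is prime to $\#W$.
\item $\sigma|_{\Gamma_{K_b}}$ is everywhere unramified.
\end{enumerate}
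\end{proposition}
\begin{proof}
Call a positive integer \emph{small} if all of its prime factors divide $\#W$. Let $S_0$ be the set of places where $\sigma$ ramifies, and let $n$ be the largest small divisor of $\prod_{v\in S_0}\#\sigma(I_{K_v})$. Choose $y\in K$ which is a uniformizer at each $v\in S_0$ and a unit at $v_0$, and put $L=E(y^{1/n})$. Tame inertia is procyclic and $p\nmid\#W$, so every inertia group of $L$ has image of order prime to $\#W$.

By Lemma \ref{lem_levi}, each such image is central in its centralizer $H$, which is a Levi subgroup of $\hG$. The image of Frobenius normalizes $H$, so its $\#W$-th power lies in $H$. After an unramified extension of degree divisible by $\#W$, the semisimplified local parameter therefore takes values in a maximal torus of $H$.

Choose a small integer $k$ so divisible that $q^k>5$, that $\bbF_{q^k}$ contains the roots of unity of order $nd^3$, and that $L\bbF_{q^k}/L$ has local degree divisible by $\#W$ above $S_0$. This is possible because Euler's function takes small integers to small integers: the primes dividing $\#W$ form an initial segment. The field $K_a=L\bbF_{q^k}$ satisfies (ii).

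We pass from $K$ to $K\bbF_{q^k}$ by constant extensions of prime degree, which are clearly extendable. The extension $K_a/K\bbF_{q^k}$ is solvable of small degree, and unramified above $v_0$. So it is a tower of Kummer extensions $K_{i+1}=K_i(y_i^{1/r})$ of prime degree, in which we can take $y_i$ to be a unit above $v_0$. Write $rd^2=r^sd'$ with $r\nmid d'$. Then $K_i(y_i^{1/r^s})$ is cyclic of degree $r^s$ over $K_i$. For $\tK_i$ we take its compositum with the constant extension of degree $d'$. This gives (i).

Finally, suppose that a prime $r$ divides the order of the image of some inertia group of $K_i$, where $i\geq a$. Then $r\nmid\#W$. At each place where this happens, the semisimplified parameter is abelian, so there is a cyclic local extension of degree $r$ which divides the order of the image of inertia by $r$. By the Grunwald--Wang theorem, these finitely many local extensions are completions of one cyclic extension $K_{i+1}/K_i$ of degree $r$. It is extendable, since its compositum with the constant extension of degree $d^2$ is cyclic of degree $rd^2$. This step decreases the least common multiple of the orders of the images of inertia. After finitely many steps we reach (iv).
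\end{proof}

\section{Automorphy}\label{sec_automorphy}

\begin{proof}[Proof of Theorem \ref{thm_intro}]
A quasi-split adjoint group is a product of groups $\Res_{L/K}H$, with $H$ quasi-split, adjoint and absolutely simple. By Shapiro's lemma, $\sigma$ corresponds to a parameter for each $H$ over $L$, and these satisfy the hypotheses of the theorem. The space $\cA_\sigma$ is the tensor product of the corresponding spaces. So we may assume that $G$ is absolutely simple.

Fix a place $v_0$ where $\sigma$ is unramified, and a tower as in Proposition \ref{prop_tower}. Write $\sigma_i=\sigma|_{\Gamma_{K_i}}$. We will twice use the following observation. Let $K'/K$ be a step of the tower, and let $v$ be a toral place of $K$. The representation $\bigotimes_{w\mid v}I(\chi_w)$ of $G(K'_v)$ is irreducible, and carries an operator $\theta_v$ compatible with $\theta$, which we normalize so that $\theta_v^r=1$. Let $D_v$ be its Jacquet module. Then
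\begin{equation}\label{eqn_local_trace}
|\tr(\theta_v\mid D_v)|\leq\#W,\quad\text{with equality if $v$ splits in $K'$.}
\end{equation}
Indeed, if $v$ does not split then $\dim D_v=\#W$. If $v$ splits then, up to a root of unity, $\theta_v$ is the cyclic permutation of $r$ tensor factors, each of dimension $\#W$.

\emph{The steps of degree prime to $\#W$.} For $i\geq a$, every place of $K_i$ is toral. By Corollary \ref{cor_isotypic}, $\cA_{\sigma_i}$ is a sum of $m_i$ copies of the irreducible representation $\bigotimes'_vI(\chi_v)$, for some $m_i\geq0$. The eigenfunction of Theorem \ref{thm_unramified} is cuspidal, by Lemma \ref{lem_projector}(ii). So $m_b=1$.

Suppose that $i\geq a$ and $m_{i+1}=1$. Apply Theorem \ref{thm_comparison} to $K_{i+1}/K_i$, with $S_2$ empty. We find
\[ m_i\,(\#W)^{\#S_1}=\tr(\theta\mid D(\sigma_{i+1})). \]
Here $D(\sigma_{i+1})=\bigotimes_{v\in S_1}D_v$. By Schur's lemma, $\theta$ acts on this space as $\bigotimes\theta_v$, up to a root of unity. So \eqref{eqn_local_trace} gives $m_i\leq1$. On the other hand, $\theta^r=1$ and the trace of $\theta$ is a rational integer, so this trace is congruent to $\dim D(\sigma_{i+1})$ modulo $r$. The dimension is a power of $\#W$, and $r\nmid\#W$. So the trace is not zero, and $m_i=1$. By induction, $m_a=1$.

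\emph{The steps of degree dividing $\#W$.} Let $S$ be a finite set of places of $K$ such that $\sigma$ and the extensions $\tK_i/K_i$ ($i<a$) are unramified away from $S$. We may choose $S$ to omit $v_0$, or to contain any given finite set. For $i\leq a$, the degree $[K_i:K]$ is prime to $p$. So \S\ref{sec_whittaker}, applied with $F_0=K_v$, gives groups $J_n(K_{i,w})$ and characters $\psi_{K_{i,w}}$ at the places $w$ above each $v\in S$. Let $V_i(n)$ be the space of vectors in $\cA_{\sigma_i}$ which are unramified away from $S$ and transform by these characters.

The Whittaker coinvariants of a principal series have dimension one \cite{CS}. Since $m_a=1$, Lemma \ref{lem_rodier} gives $\dim V_a(n)=1$ for all large $n$.

Suppose that $i<a$ and $\dim V_{i+1}(n)=1$. Choose a place $x$ of $K_i$, not above $S$, which splits completely in $EK_{i+1}$ and has $q_x>5$. It is toral. Apply Theorem \ref{thm_comparison} with $S_1=\{x\}$, and with $S_2$ the set of places above $S$. By Corollary \ref{cor_isotypic},
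\[ \dim D(\sigma_i)=\#W\cdot\dim V_i(n),\qquad D(\sigma_{i+1})\cong D_x\otimes V_{i+1}(n). \]
By \eqref{eqn_local_trace}, the trace of $\theta$ on the second space has absolute value $\#W$. Hence $\dim V_i(n)=1$. By induction, $\dim V_0(n)=1$ for all large $n$.

\emph{Conclusion.} By Lemma \ref{lem_rodier}, the Whittaker coinvariants of $\cA_\sigma^{U^S}$ at the places in $S$ have dimension one. So $\cA_\sigma$ has exactly one irreducible constituent $\Pi$ which is unramified outside $S$ and generic at every place in $S$, and $\Pi$ has multiplicity one. Since $G$ is adjoint, genericity does not depend on the choice of generic character. For $v\notin S$, the representation $\Pi_v$ is unramified with bounded Satake parameter, so it is also generic \cite{CS}.

We can enlarge $S$ to contain the ramified places of any given cuspidal representation. So $\Pi$ is the only everywhere generic constituent of $\cA_\sigma$. This proves (ii) and (iii), and shows that $\Pi$ is independent of $v_0$ and of the tower. Taking $v_0\notin S$, we see that $\Pi$ is unramified at every place where $\sigma$ is unramified. Part (i) now follows from Theorem \ref{thm_lafforgue} and Lemma \ref{lem_dense}.
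\end{proof}

\subsection{Base change and descent}

\begin{corollary}\label{cor_bc}
Let $G$ be a quasi-split adjoint group over $K$ with $p\nmid\#W$, and let $L/K$ be any finite separable extension.
\begin{enumerate}
\item Let $\Pi$ be a cuspidal automorphic representation of $G(\bbA_K)$ whose parameter is dense and has finite local monodromy. Then there is a cuspidal automorphic representation of $G(\bbA_L)$ which is the base change of $\Pi$ at almost all places.
\item Let $\Pi_L$ be a cuspidal automorphic representation of $G(\bbA_L)$ whose parameter is dense, has finite local monodromy, and extends to a parameter of $\Gamma_K$. Then there is a cuspidal automorphic representation of $G(\bbA_K)$ whose base change is $\Pi_L$ at almost all places.
\end{enumerate}
\end{corollary}
\begin{proof}
A parameter of $\Gamma_K$ satisfies the hypotheses of Theorem \ref{thm_intro} if and only if its restriction to $\Gamma_L$ does.
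\end{proof}

For split $G$ and cyclic $L/K$, part (ii) is the descent conjecture \cite[Conjecture 11.6]{BHKT}, for the groups and parameters considered here.

\begin{thebibliography}{AGKRRV}

\bibitem[AGKRRV]{AGKRRV} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum and Y.~Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[BHT]{BHT} R.~Beuzart-Plessis, M.~Harris and J.~A.~Thorne, \emph{Inductive construction of supercuspidal $L$-packets}, arXiv:2502.20611.

\bibitem[BFHKT]{BFHKT} G.~B\"ockle, T.~Feng, M.~Harris, C.~Khare and J.~A.~Thorne, \emph{Cyclic base change of cuspidal automorphic representations over function fields}, Compos. Math. 160 (2024).

\bibitem[BHKT]{BHKT} G.~B\"ockle, M.~Harris, C.~Khare and J.~A.~Thorne, \emph{$\hG$-local systems on smooth projective curves are potentially automorphic}, Acta Math. 223 (2019).

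\bibitem[Cas]{Cas} W.~Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.

\bibitem[CS]{CS} W.~Casselman and J.~Shalika, \emph{The unramified principal series of $p$-adic groups II. The Whittaker function}, Compos. Math. 41 (1980).

\bibitem[CF]{CF} S.~Cotner and T.~Feng, \emph{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.

\bibitem[Fin]{Fin} J.~Fintzen, \emph{Types for tame $p$-adic groups}, Ann. of Math. 193 (2021).

\bibitem[FK]{FK} Y.~Flicker and D.~Kazhdan, \emph{A simple trace formula}, J. Analyse Math. 50 (1988).

\bibitem[GR]{GR} D.~Gaitsgory and S.~Raskin, \emph{Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.

\bibitem[GHS]{GHS} W.~T.~Gan, M.~Harris and W.~Sawin, \emph{Local parameters of supercuspidal representations}, with an appendix by R.~Beuzart-Plessis, Forum Math. Pi 12 (2024).

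\bibitem[GL]{GL} A.~Genestier and V.~Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

\bibitem[Har]{Har} G.~Harder, \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. Reine Angew. Math. 274/275 (1975).

\bibitem[Key]{Key} C.~D.~Keys, \emph{$L$-indistinguishability and $R$-groups for quasisplit groups: unitary groups in even dimension}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).

\bibitem[Kot]{Kot} R.~Kottwitz, \emph{Base change for unit elements of Hecke algebras}, Compos. Math. 60 (1986).

\bibitem[Lab90]{Lab90} J.-P.~Labesse, \emph{Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable}, Duke Math. J. 61 (1990).

\bibitem[Lab99]{Lab99} J.-P.~Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque 257 (1999).

\bibitem[Laf02]{Laf02} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

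\bibitem[Laf18]{Laf18} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[LH]{LH} S.~D.~Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.

\bibitem[LV]{LV} E.~Lindenstrauss and A.~Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. 17 (2007).

\bibitem[MW]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.

\bibitem[OAI]{OAI} OpenAI, \emph{The restricted geometric Langlands equivalence in positive characteristic}, preprint, 24 September 2026, github.com/openai/math.

\bibitem[Rod]{Rod} F.~Rodier, \emph{Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, in Non-commutative harmonic analysis, Lecture Notes in Math. 466, Springer, 1975.

\bibitem[Sol]{Sol} M.~Solleveld, \emph{On principal series representations of quasi-split reductive $p$-adic groups}, Pacific J. Math. 334 (2025).

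\bibitem[Spr]{Spr} T.~A.~Springer, \emph{Some arithmetical results on semi-simple Lie algebras}, Publ. Math. IH\'ES 30 (1966).

\end{thebibliography}
\end{document}
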